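\documentclass[english]{smfart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}

\title[Divisibility of the Hodge class]{Divisibility of the Hodge class and the integral Hodge conjecture for Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter

\begin{abstract}
We extend Deligne's non-residual finiteness theorem to higher degrees: for $k\le\lfloor g^2/4\rfloor$, the $k$-th power of the Hodge class has bounded divisibility on the finite index subgroups of $Sp(2g,\Z)$. In contrast, for most odd $N$, every $k$-dimensional subvariety of $\A_g(N)$ has degree divisible by $N^k$. Hence the integral Hodge conjecture fails for Siegel modular varieties.
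\end{abstract}

\subjclass{11 F 75, 14 C 30, 14 G 35, 20 J 06}
\maketitle
\mainmatter

\section{Introduction and statements}

Fix $g\ge2$. We write $Sp(2g,N)$ for the principal congruence subgroup of level $N$ in $Sp(2g,\Z)$, and $\A_g(N)$ for the corresponding quotient of the Siegel space. The letter $\lambda$ stands both for the Hodge line bundle and for its first Chern class. Homology and cohomology are integral unless other coefficients are shown. For a finite index subgroup $\Gamma\subset Sp(2g,\Z)$ and $k\ge1$, define $\delta_k(\Gamma)\ge0$ by
\[
\langle\lambda^k,H_{2k}(\Gamma)\rangle=\delta_k(\Gamma)\,\Z .
\]
Thus $\delta_k(\Gamma)$ is the divisibility of $\lambda^k$ in $H^{2k}(\Gamma)$ modulo torsion.

Deligne's theorem \cite{De}, that the central extension of $Sp(2g,\Z)$ with class $\lambda$ is not residually finite, amounts to saying that $\delta_1(\Gamma)$ always divides $2$. Funar and Pitsch \cite{FP}, following Putman \cite{Pu}, determined the levels at which $\lambda$ becomes divisible by $2$, and deduced the Schur multiplier of $Sp(2g,\Z/D\Z)$ for $4\mid D$. This leaves two questions. Does Deligne's phenomenon persist in higher degrees? And are the homology classes of small degree which it produces algebraic? Our first result answers the first question, far beyond the stable range:

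\begin{theorem}\label{top}
Let $g\ge2$.
\begin{enumerate}
\item There is an integer $b_g\ge1$ such that $\delta_k(\Gamma)$ divides $b_g$ for every finite index subgroup $\Gamma\subset Sp(2g,\Z)$ and every $k\le\lfloor g^2/4\rfloor$.
\item If $k\le g/2$, then $\delta_k(\Gamma)$ divides $2^{2k-1}$.
\end{enumerate}
\end{theorem}

The case $k=1$ is Deligne's theorem. The range in (1) is asymptotically optimal, since the conclusion is false for $k>g(g+1)/4$ (see section \ref{sharp}).

Algebraic cycles behave in the opposite way. For $N\ge3$, the line bundle $\lambda$ extends to an ample line bundle on the Satake compactification $\A_g(N)^*$, and we measure degrees with it. Let $N'$ be the product of the prime powers $p^n$ exactly dividing $N$ such that $p$ is odd, and either $N\ge3p^n$ or $p>2g+1$. So $N'=N$ for odd $N$, unless $N$ is a power of a prime $p\le 2g+1$.

\begin{theorem}\label{alg}
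For $g\ge1$ and $N\ge3$, the degree of every $k$-dimensional closed subvariety of the complex variety $\A_g(N)^*$ is divisible by $(N')^k$.
\end{theorem}

The two statements together give our main application:

\begin{theorem}\label{ihc}
Let $g\ge3$, $N\ge3$ and $1\le k<g/2$, and let $\overline X$ be a smooth projective toroidal compactification of $\A_g(N)$. There is an integral Hodge class $z\in H_{2k}(\overline X)$ such that $rz$ is algebraic only if $(N')^k$ divides $r$. In particular, the integral Hodge conjecture for $k$-cycles fails on $\overline X$ as soon as $N'>1$.
\end{theorem}

There is a similar statement for families of curves:

\begin{corollary}\label{curves}
Let $g\ge5$, and let $N$ be odd and not a power of a prime $p\le2g+1$, with $N>1$.
\begin{enumerate}
\item Some genus $g$ surface bundle over a closed surface has trivial monodromy on mod $N$ homology and signature $4$. Every holomorphic bundle with such monodromy has signature divisible by $4N$.
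\item The integral Hodge conjecture for $1$-cycles fails on every smooth projective compactification of $\mathcal M_g(N)$ to which the period map to $\A_g(N)^*$ extends.
\end{enumerate}
\end{corollary}

For comparison, Calegari \cite{Ca} described the stable homology of the congruence tower of $SL_n(\Z)$ by $K$-theory, and Feng, Galatius and Venkatesh \cite{FGV} studied the stable Hodge classes at level one. Those methods are confined to degrees that are linear in the rank. Counterexamples to the integral Hodge conjecture of infinite order were first found by Koll\'ar \cite{Ko}, on very general hypersurfaces. Hassett--Tschinkel and Totaro (see \cite{To}) obtained some over number fields, and Engel, de Gaay Fortman and Schreieder \cite{EGS} obtained some on very general abelian varieties. As far as we know, none was known on Siegel modular varieties.

The proofs use reduction modulo $p$ in two ways. If $p\nmid N$, the supersingular locus contains complete subvarieties which lift to every level prime to $p$ with unchanged degree. Together with the congruence subgroup property, this gives Theorem \ref{top}. These subvarieties are due to Moret-Bailly \cite{MB} and Li--Oort \cite{LO}. If $p^n\mid N$, we show that the level structure forces the reduction of any subvariety to factor through the $n$-th Frobenius, which gives Theorem \ref{alg}. For $g=1$ this is visible in \cite{KM}. Over the ordinary locus it follows from Serre--Tate theory, which is used for a related purpose in \cite{FKW}. The new point is that no ordinarity is needed. The idea of proving divisibility of all degrees by a degeneration is Koll\'ar's, and inseparable degenerations appear in \cite{To}.

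\section{Preliminaries}

\subsection{Divisibility and transfer}
We write $v_\ell$ for the $\ell$-adic valuation, with $v_\ell(\ell)=1$ and $v_\ell(0)=\infty$.

\begin{lemma}\label{transfer}
Let $\Gamma'\subset\Gamma$ be finite index subgroups of $Sp(2g,\Z)$. Then $\delta_k(\Gamma)$ divides $\delta_k(\Gamma')$, which divides $[\Gamma:\Gamma']\,\delta_k(\Gamma)$. Moreover, $\delta_k(\Gamma)$ divides $\delta_m(\Gamma)$ for $k\le m$.
\end{lemma}

\begin{proof}
The map $H_{2k}(\Gamma')\to H_{2k}(\Gamma)$ preserves the pairing with $\lambda^k$, and the transfer multiplies this pairing by the index. For the last claim, take the cap product with $\lambda^{m-k}$.
\end{proof}

For $g\ge2$ every finite index subgroup of $Sp(2g,\Z)$ contains some $Sp(2g,N)$, by \cite{BMS}. So it is enough to prove Theorem \ref{top} for these groups, and we may replace $N$ by any multiple.

\subsection{Integral models}\label{models}
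For $N\ge3$, let $\A_{g,N}$ be the moduli scheme over $\Z[1/N,\zeta_N]$ of principally polarized abelian schemes of dimension $g$ with a symplectic level $N$ structure. Its complex fibre is $\A_g(N)$, which is a classifying space for $Sp(2g,N)$. Let $\omega$ be the bundle of invariant differentials, so that $\lambda=\det\omega$. We use the following facts from (\cite{FC}, chap. III--V).

\begin{enumerate}
\item[(a)] The scheme $\A_{g,N}$ has a smooth proper compactification whose boundary is a relative normal crossings divisor. Hence, for $p\nmid N\ell$, specialization gives an isomorphism
\[
H^*(\A_{g,N}\otimes\overline\F_p;\Z_\ell)\simeq H^*(\A_g(N);\Z_\ell)
\]
which respects Chern classes.
\item[(b)] The Kodaira--Spencer map $\omega\otimes\omega\to\Omega^1_{\A_{g,N}}$ is surjective.
\item[(c)] The Satake compactification $\A_{g,N}^*$ is projective and flat, and $\lambda$ extends to an ample line bundle on it. Its strata are copies of $\A_{h,N}$, $h\le g$. The inclusion of a stratum extends to a finite map $\A_{h,N}^*\to\A_{g,N}^*$, under which $\lambda$ pulls back to $\lambda$.
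\item[(d)] Let $R$ be a complete discrete valuation ring over $\Z[1/N,\zeta_N]$, and let $A$ be a point of $\A_{g,N}$ over its fraction field. Then $A$ has semi-abelian reduction. The abelian part $B$ of its Raynaud extension is a principally polarized abelian scheme over $R$, of some dimension $h$, with a level $N$ structure. The point $A$ specializes in $\A_{g,N}^*$ to the point of a stratum $\A_{h,N}$ defined by the special fibre of $B$. For every $m$ invertible in the fraction field, the Galois module $B[m]$ is a subquotient of $A[m]$.
\end{enumerate}

\subsection{The Hodge--Tate map}
Let $R$ be a ring and $B$ an abelian scheme over $R$. A point $y\in B^\vee[p^n](R)$ is a character $y:B[p^n]\to\mu_{p^n}$. It defines an element
\[
\alpha(y)=y^*(dT/T)\in\omega_{B[p^n]}=\omega_B/p^n .
\]
We need the following theorem of Faltings and Fargues (\cite{FGL}, Thm. II.1.1).

\begin{theorem}\label{ht}
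Let $p$ be odd, and let $R$ be the ring of integers of a complete algebraically closed valued extension of $\Q_p$. Then the elements $\alpha(y)$ generate a submodule of $\omega_B/p^n$ which contains $(\zeta_p-1)\,\omega_B/p^n$.
\end{theorem}

\section{Proof of Theorem \ref{top}}

\subsection{Reducing the proof to characteristic $p$}

\begin{proposition}\label{cycle}
Let $N\ge3$ and let $p\nmid N$ be a prime. Let $Z$ be a projective variety of dimension $k$ over $\overline\F_p$, and let $A\to Z$ be a principally polarized abelian scheme of dimension $g$ such that $A[N]$ is constant. Put $d=(\det\omega_A)^k\cdot Z$. Then, for every prime $\ell\ne p$,
\[
v_\ell\big(\delta_k(Sp(2g,N))\big)\le v_\ell(d).
\]
\end{proposition}

\begin{proof}
A symplectic basis of $A[N]$ defines a map $f:Z\to\A_{g,N}\otimes\overline\F_p$. Put $\delta=\delta_k(Sp(2g,N))$, and write $\lambda^k=\delta x+t$ in $H^{2k}(\A_g(N))$ with $t$ torsion. By (a), a relation of the same form holds in $H^{2k}(\A_{g,N}\otimes\overline\F_p;\Z_\ell)$. Pull it back by $f$ and apply the trace map $H^{2k}(Z;\Z_\ell)\to\Z_\ell$. The trace kills torsion, so $d\in\delta\Z_\ell$.
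\end{proof}

\subsection{The supersingular locus}
We prove part (1). Set $m=\lfloor g^2/4\rfloor$ and fix a prime $p$. Choose an auxiliary level $M\ge3$ prime to $p$. By \cite{LO}, the supersingular locus of $\A_{g,M}\otimes\overline\F_p$ is complete and of pure dimension $m$. Take one of its components. By \cite{Oo}, over a finite extension of the function field of this component, the universal abelian variety is isogenous to $E^g$, where $E$ is an elliptic curve over $\overline\F_p$. Let $Z_p$ be the normalization of the component in that extension, and let $A\to Z_p$ be the induced abelian scheme.

For each prime $q\ne p$, the Tate module $T_qA$ at the generic point is a lattice in $T_q(E^g)\otimes\Q$. The Galois action on it is therefore trivial. Since $Z_p$ is normal, $A[N]$ is constant for \emph{every} $N$ prime to $p$. Moreover,
\[
d_p=(\det\omega_A)^m\cdot Z_p
\]
is positive, because $\lambda$ is ample and $Z_p\to\A_{g,M}\otimes\overline\F_p$ is finite.

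Now let $N=p^aN_0$, with $N_0\ge3$ prime to $p$. The index of $Sp(2g,N)$ in $Sp(2g,N_0)$ is the order of $Sp(2g,\Z/p^a\Z)$, which divides a power of $p$ times $|Sp(2g,\F_p)|$. Lemma \ref{transfer} and Proposition \ref{cycle} give, for $\ell\ne p$,
\[
v_\ell\big(\delta_m(Sp(2g,N))\big)\le v_\ell\big(d_p\,|Sp(2g,\F_p)|\big).
\]
We may assume that $5\mid N$. Then this inequality applies with $p=2$ for odd $\ell$, and with $p=3$ for $\ell=2$. By Lemma \ref{transfer}, part (1) holds with
\[
b_g=d_2\,d_3\,|Sp(2g,\F_2)|\,|Sp(2g,\F_3)|.
\]

\subsection{Families over Lagrangian Grassmannians}
For part (2) we need families of known degree. We use a higher-dimensional form of Moret-Bailly's pencils, which is classical (compare \cite{MB,LO}).

\begin{lemma}\label{lagr}
Let $p$ be odd and $k\le g/2$. There are a projective variety $Z$ of dimension $k$ over $\overline\F_p$ and a principally polarized abelian scheme $A\to Z$ of dimension $g$, such that $A[N]$ is constant for all $N$ prime to $p$, and
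\[
(\det\omega_A)^k\cdot Z=2^{k-1}(p-1)^k .
\]
\end{lemma}

\begin{proof}
Multiplying by a constant abelian variety, we may assume that $g=2k$. For a vector bundle $\LL$ in characteristic $p$, let $\LL[F]$ be the kernel of the relative Frobenius $\LL\to F^*\LL$ of the associated vector group. Homomorphisms between such group schemes are the linear maps of the bundles, and the Cartier dual of $\LL[F]$ is $\LL^\vee[F]$.

Let $E$ be a supersingular elliptic curve. By \cite{MB}, the surface $E^2$ has a polarization whose kernel is the Frobenius kernel $\alpha_p^2$. Taking products, we get a polarization $\eta$ of $Y=E^{2k}$ with kernel $V[F]$, where $V=\operatorname{Lie}Y$. The commutator pairing on $V[F]$ is perfect and skew-symmetric, so it comes from a symplectic form on $V$.

Let $\LL$ be the tautological bundle on the Grassmannian $G$ of Lagrangian subspaces of $V$. Then $H=\LL[F]$ is an isotropic subgroup scheme of $\ker\eta\times G$, of order $p^k$. Hence $\eta$ descends to a principal polarization of $A=(Y\times G)/H$. For $N$ prime to $p$, the group scheme $A[N]$ is the constant one $Y[N]$.

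The Lie complex of $H$ can be computed from either of the isogenies $Y\times G\to A$ and $\LL\to F^*\LL$. This gives
\[
[\operatorname{Lie}A]-[V]=[F^*\LL]-[\LL]
\]
in $K_0(G)$. Therefore $c_1(\omega_A)=(p-1)\,c_1(\LL^\vee)$, and $c_1(\LL^\vee)$ is the hyperplane class of the Pl\"ucker embedding.

The big cell of $G$ is the space of symmetric $k\times k$ matrices, and the Pl\"ucker coordinates are the minors. Let $Z$ be the closure of the set of matrices $xx^\top$, where $x$ is a column vector. Its non-zero coordinates are $1$ and the $x_ix_j$. So $Z$ is the cone over the quadratic Veronese embedding of $\mathbb P^{k-1}$. It has dimension $k$ and degree $2^{k-1}$.
\end{proof}

Given $N\ge3$ and a prime $\ell$, choose a prime $p\nmid N$ with $p\equiv-1\pmod{4\ell}$. Then $v_\ell(p-1)=v_\ell(2)$. Proposition \ref{cycle} and Lemma \ref{lagr} give
\[
v_\ell\big(\delta_k(Sp(2g,N))\big)\le v_\ell(2^{2k-1}).
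\]
Since $\ell$ is arbitrary, this proves part (2). \qed

\section{Proof of Theorem \ref{alg}}

\subsection{Reducing the proof to a local statement}
Let $p$ be odd, let $n\ge1$, and let $M\ge3$ be prime to $p$. Let $K$ be a finite extension of $\Q_p$ containing $\zeta_{p^nM}$, with ring of integers $\O$, uniformizer $\varpi$ and residue field $k_0$. Call an $\O$-algebra $R$ \emph{admissible} if it is a complete discrete valuation ring with uniformizer $\varpi$, and its residue field $\kappa$ is finitely generated over $k_0$. The heart of the proof is the following statement.

\begin{proposition}\label{frob}
Let $R$ be admissible. Let $B$ be a principally polarized abelian scheme of dimension $h$ over $R$, with a level $M$ structure. Assume that all $p^n$-torsion points of $B$ are rational over the fraction field of $R$. Then the point of $\A_{h,M}\otimes k_0$ defined by the special fibre of $B$ has residue field contained in $\kappa^{p^n}$.
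\end{proposition}

We prove it in section \ref{ks}, and first deduce the theorem from it.

Let $Z\subset\A_g(N)^*$ be irreducible of dimension $k\ge1$, and let $p^n$ be one of the factors of $N'$. We must show that $p^{nk}$ divides $\deg Z$. If $Z$ lies in the boundary, then by (c) it is the birational image of a subvariety of some $\A_h(N)^*$ which meets $\A_h(N)$ and has the same degree. So we may assume that $Z$ meets $\A_g(N)$.

Write $N=p^nM$. We may also assume that $M\ge3$. Indeed, otherwise $p>2g+1$. Choose then an odd prime $q\nmid N$ which is a primitive root modulo $p$. The order
\[
|Sp(2g,\F_q)|=q^{g^2}\prod_{i=1}^g(q^{2i}-1)
\]
is prime to $p$. The degrees of the components of the preimage of $Z\cap\A_g(N)$ in $\A_g(Nq)$, taken after closure, add up to $|Sp(2g,\F_q)|\deg Z$. So it suffices to treat the level $Nq$.

The variety $Z$ is defined over a finitely generated extension of $\Q(\zeta_N)$. Such a field embeds in a finite extension $K$ of $\Q_p$, so we may regard $Z$ as a geometrically integral variety over $K$. Put $Y=\A_{g,M}^*\otimes\O$. Forgetting the level at $p$ gives a finite map $Z\to Y_K$, compatible with $\lambda$.

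Let $\mathcal Z$ be the normalization, in the function field $K(Z)$, of the closure in $Y$ of the image of $Z$. It is flat over $\O$ and finite over $Y$, and its generic fibre is the normalization of $Z$. By the reduced fibre theorem \cite{BLR}, after enlarging $K$ we may assume that its special fibre is generically reduced. Intersection numbers are constant in flat projective families, so
\[
\deg Z=\sum_j\lambda^k\cdot Z_j ,
\]
where the $Z_j$ are the irreducible components of the special fibre.

Fix $j$, and let $R$ be the completed local ring of $\mathcal Z$ at the generic point of $Z_j$. It is admissible, and its residue field $\kappa=k_0(Z_j)$ has transcendence degree $k$. Over $K(Z)$ we have an abelian variety $A$ with a level $N$ structure. Apply (d), at level $M$, to $A$ over the fraction field of $R$. The resulting abelian scheme $B$ has all its $p^n$-torsion rational, because $B[p^n]$ is a subquotient of $A[p^n]$.

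Let $W_j\subset Y\otimes k_0$ be the image of $Z_j$. By (d) and Proposition \ref{frob},
\[
k_0(W_j)\subset\kappa^{p^n}\subset\kappa .
\]
As $k_0$ is perfect, $[\kappa:\kappa^{p^n}]=p^{nk}$. Hence $p^{nk}$ divides the degree of the finite map $Z_j\to W_j$, and so it divides $\lambda^k\cdot Z_j$. Summing over $j$ proves Theorem \ref{alg}.

\subsection{Vanishing of the Kodaira--Spencer map}\label{ks}
Keep the hypotheses of Proposition \ref{frob}. Put $\overline R=R/p^n$, $\overline B=B\otimes\overline R$ and $\Omega=\Omega^1_{\overline R/\O}$. Since $\overline B$ is smooth over $\overline R$, the sequence
\[
0\to\O_{\overline B}\otimes\Omega\to\Omega^1_{\overline B/\O}\to\Omega^1_{\overline B/\overline R}\to0
\]
is exact. Its connecting homomorphism is the Kodaira--Spencer map
\[
KS:\ \omega_B/p^n\to H^1(\overline B,\O_{\overline B})\otimes\Omega .
\]

\begin{lemma}\label{dlog}
We have $KS(\alpha(y))=0$ for every $y\in B^\vee[p^n](R)$.
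\end{lemma}

\begin{proof}
It suffices to lift $\alpha(y)$ to a global section of $\Omega^1_{\overline B/\O}$. We use the description of $\alpha$ by logarithmic derivatives, which goes back to Coleman \cite{Co}.

The isogeny $[p^n]:B\to B$ is a torsor under $B[p^n]$. Its push-out by $y$ is a $\mathbb G_m$-torsor, which is Zariski locally trivial. So $B$ is covered by open sets $U$ for which there is a unit $t$ on $[p^n]^{-1}(U)$ satisfying
\[
t(b+x)=y(x)\,t(b),\qquad x\in B[p^n].
\]
The function $t^{p^n}$ is invariant, hence equals $[p^n]^*f$ for a unit $f$ on $U$. Another choice of $t$ multiplies $f$ by the $p^n$-th power of a unit. Therefore the absolute forms $df/f$ glue, modulo $p^n$, to a section
\[
s\in H^0(\overline B,\Omega^1_{\overline B/\O}).
\]

The image of $s$ in $\Omega^1_{\overline B/\overline R}$ is a global form, hence invariant, so we may compute it along the zero section. Take $U$ containing that section. In $\Omega^1_{B/R}=\O_B\otimes\omega_B$ we have $[p^n]^*(df/f)=p^n\,dt/t$. Now $[p^n]^*$ acts on $\omega_B$ as multiplication by $p^n$, and $\omega_B$ is torsion free. So the relative forms $df/f$ and $dt/t$ take the same value in $\omega_B$ along the zero section. Finally, the restriction of $t$ to $B[p^n]$ is $t(0)\,y$. The image of this value in $\omega_{B[p^n]}$ is therefore $y^*(dT/T)=\alpha(y)$.
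\end{proof}

The second ingredient is elementary, and we prove it in section \ref{deriv}. Extend $v_p$ to $R$.

\begin{lemma}\label{cartier}
Let $R$ be admissible and $u\in R$. If $v_p(\theta u)>n-1$ for every $\O$-derivation $\theta:R\to R$, then the residue class of $u$ lies in $\kappa^{p^n}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{frob}]
Since $B^\vee\simeq B$, all geometric points of $B^\vee[p^n]$ in characteristic zero are rational over the fraction field of $R$, and so they extend over $R$. Apply Theorem \ref{ht} over the integers of the completed algebraic closure of this field. These integers are faithfully flat over $R$. Hence the elements $\alpha(y)$, $y\in B^\vee[p^n](R)$, generate an $R$-submodule containing $(\zeta_p-1)\,\omega_B/p^n$. By Lemma \ref{dlog},
\[
(\zeta_p-1)\,KS=0 .
\]

Let $\varphi:\operatorname{Spec}R\to\A_{h,M}\otimes\O$ be the classifying map. The polarization turns $KS$ into a map $\omega_B\otimes\omega_B\to\Omega$. This map is the pull-back of the universal Kodaira--Spencer map, followed by the differential of $\varphi$. By (b), the differential of $\varphi$, with values in $\Omega$, is therefore killed by $\zeta_p-1$.

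Let $u\in R$ be the pull-back of a function in the local ring at the image of the closed point. Then $(\zeta_p-1)\,du=0$ in $\Omega$. Every $\O$-derivation $\theta$ of $R$ induces one of $\overline R$, so $(\zeta_p-1)\,\theta u\in p^nR$. As $p$ is odd,
\[
v_p(\theta u)\ge n-\frac1{p-1}>n-1 .
\]
Lemma \ref{cartier} now shows that the residue class of $u$ lies in $\kappa^{p^n}$.
\end{proof}

\subsection{Proof of Lemma \ref{cartier}}\label{deriv}
Choose $t_1,\dots,t_k\in R$ lifting a separating transcendence basis of $\kappa$ over $k_0$. Let $P$ and $P'$ be the completions of $\O[t_1,\dots,t_k]$ and $\O[t_1^{p^n},\dots,t_k^{p^n}]$ at the prime $(\varpi)$. Then $R$ is a finite unramified extension of $P$. So the derivations $\theta_j=t_j\,\partial/\partial t_j$ of $P$ extend uniquely to $R$. Clearly $\theta_j(P')\subset p^nP'$.

The field $\kappa^{p^n}$ is a finite separable extension of the residue field of $P'$. By Hensel's lemma it is the residue field of an unramified extension $R'=P'[w]$ contained in $R$. Differentiating the minimal polynomial of $w$ shows that
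\[
\theta_j(R')\subset p^nR' .
\]

The monomials $t^I$, with $0\le I_j<p^n$, reduce to a basis of $\kappa$ over $\kappa^{p^n}$. Hence they form a basis of $R$ over $R'$, and the valuation of an element of $R$ is the least valuation of its coordinates. Write $u=\sum_Iu_It^I$ with $u_I\in R'$. Then
\[
\theta_ju\equiv\sum_I I_j\,u_I\,t^I\pmod{p^nR}.
\]
The hypothesis gives $v_p(I_ju_I)>n-1$ for all $I$ and $j$. If $I\ne0$, there is $j$ with $0<I_j<p^n$, so that $v_p(I_j)\le n-1$. It follows that $v_p(u_I)>0$. Thus $u\equiv u_0\pmod\varpi$, and the residue class of $u_0$ lies in $\kappa^{p^n}$. \qed

\section{Proof of Theorem \ref{ihc}}

\subsection{Hodge classes which are not algebraic}
Put $X=\A_g(N)$. By Theorem \ref{top}(2), there is a class $z_0\in H_{2k}(X)$ such that $\langle\lambda^k,z_0\rangle$ is a power of $2$. Let $z$ be its image in $H_{2k}(\overline X)$.

By Borel's theorem \cite{Bo}, in the range given in \cite{LS,Ts}, the rational cohomology of $X$ in degrees less than $g$ is generated by the Chern classes of $\omega$. As $2k<g$, the mixed Hodge structure $H^{2k}(X;\Q)$ is of type $(k,k)$. The restriction $H^{2k}(\overline X;\Q)\to H^{2k}(X;\Q)$ is a morphism of mixed Hodge structures, so it kills $H^{a,b}(\overline X)$ for $(a,b)\ne(k,k)$. Hence $z$ pairs trivially with these spaces, which means that $z$ is a Hodge class.

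The identity of $X$ extends to a morphism $\pi:\overline X\to\A_g(N)^*$. For an irreducible $Z\subset\overline X$ of dimension $k$, the number $(\pi^*\lambda)^k\cdot Z$ is zero if $\dim\pi(Z)<k$, and is a multiple of $\deg\pi(Z)$ otherwise. By Theorem \ref{alg}, it is always divisible by $(N')^k$. So if $rz$ is algebraic, then $(N')^k$ divides $r\langle\lambda^k,z_0\rangle$. Since $N'$ is odd, $(N')^k$ divides $r$. \qed

\subsection{Proof of Corollary \ref{curves}}
The variety $\mathcal M_g(N)$ is a classifying space for the level $N$ mapping class group. Putman \cite{Pu} proved that, for $g\ge5$ and odd $N$, the group $H^2(\mathcal M_g(N))$ modulo torsion is infinite cyclic, generated by $\lambda$. So there is $z_0\in H_2(\mathcal M_g(N))$ with $\langle\lambda,z_0\rangle=1$.

Represent $z_0$ by a map from a closed oriented surface. The signature of a surface bundle is four times the degree of $\lambda$ on its base, so the induced bundle has signature $4$. A holomorphic bundle with trivial mod $N$ monodromy defines a morphism from its base to $\A_g(N)$. By Theorem \ref{alg}, the degree of $\lambda$ on the base is then divisible by $N'=N$. This proves (1).

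For (2), the image of $z_0$ in the compactification is a Hodge class by the argument of the previous subsection. It has degree $1$, while every algebraic curve has degree divisible by $N$. \qed

\subsection{Sharpness}\label{sharp}
We indicate how far the statements can be improved.

\begin{remark}
Theorem \ref{top}(1) fails for $k>g(g+1)/4$. Indeed, by work of Scholze \cite{Sc} and Hansen--Johansson \cite{HJ}, the $\ell$-adic completed cohomology of $Sp(2g,\Z)$ vanishes in degrees greater than $g(g+1)/2$. So, for such $k$ and any $n$, the class $\lambda^k$ vanishes modulo $\ell^n$ on some congruence subgroup $\Gamma$, and $\ell^n$ divides $\delta_k(\Gamma)$. Our range is therefore exact for $g=2$. We have not decided the cases $\lfloor g^2/4\rfloor<k\le g(g+1)/4$.
\end{remark}

\begin{remark}
Powers of $2$ do occur in Theorem \ref{top}(2). The class $\lambda$ is divisible by $2$ modulo torsion on $Sp(2g,2)$, see \cite{Pu,FP}. Hence $2^k$ divides $\delta_k(\Gamma)$ for every $\Gamma\subset Sp(2g,2)$.
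\end{remark}

\begin{remark}
The exponent $k$ in Theorem \ref{alg} is optimal for $k\le g$. For an odd prime $p$, the degree of $\lambda$ on the modular curve $\A_1(p)^*$ is $p(p^2-1)/24$. The product of $k$ copies of this curve maps to $\A_g(p)^*$, and has degree $k!\,\big(p(p^2-1)/24\big)^k$. For $p>2g+1$, the $p$-adic valuation of this number is exactly $k$. The curve $\A_1(3)^*$ has degree $1$, so $N'$ cannot always be replaced by the odd part of $N$.
\end{remark}

\end{document}
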